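\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\csch}{csch}
\DeclareMathOperator{\osc}{osc}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title[Soliton resolution for the NLS-$\delta$ equation on a star graph]
{Soliton resolution for the repulsive cubic NLS equation with the $\delta$-interaction on a star graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q55, 35B40; Secondary: 35R02, 37K40, 81Q35.}
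\keywords{Nonlinear Schr\"odinger equation, point interaction, star graph, standing wave, soliton resolution, asymptotic stability, Liouville theorem.}

\begin{document}

\begin{abstract}
We consider the repulsive cubic nonlinear Schr\"odinger equation on a star graph with a $\delta$-interaction of strength $\alpha$ at the vertex. The line with a $\delta$-potential is a particular case. For $\alpha<0$ we prove that every finite energy solution converges, up to a phase, to a single standing wave or to zero, both uniformly on the graph and locally in the energy norm. For $\alpha\geq0$ the limit is zero. No smallness, symmetry, decay or genericity is assumed. The key step is the universal bound $|u(t,x)|^2\leq 5/(4x^2)$ for typical limit solutions. It comes from a Harnack-type inequality for the heat equation, and its constant is small enough for a Morawetz identity to force rigidity.
\end{abstract}

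\maketitle

\section{Introduction}
Glue $N\geq1$ copies of $\R_+$ at the origin and call the resulting star graph $\mathcal G$. This paper concerns the repulsive (defocusing) cubic NLS-$\delta$ equation
\begin{equation}\label{NLS}
i\partial_t\bb U-\bb H^\alpha_\delta\bb U-2|\bb U|^2\bb U=0,\qquad \bb U=(u_k(t,x))_{k=1}^N .
\end{equation}
The nonlinearity is taken edge by edge, and the factor $2$ is a normalization. The operator $\bb H^\alpha_\delta$, $\alpha\in\R$, acts as $-d^2/dx^2$ on
$$D_\alpha=\Big\{\bb U\in H^2(\mathcal G):\ u_1(0)=\dots=u_N(0),\ \sum_{k=1}^Nu_k'(0)=\alpha u_1(0)\Big\}.$$
For $N=2$ this is the Gross--Pitaevskii equation $iu_t+u_{xx}-\alpha\delta(x)u=2|u|^2u$ on the line, which models a condensate or an optical beam near a point defect. For $N\geq3$ it models a junction of thin waveguides (see \cite{Noj}). The flow acts on the space $\EE$ of $H^1$-functions continuous at the vertex, and it preserves the mass and the energy
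$$Q(\bb U)=\|\bb U\|_2^2,\qquad E(\bb U)=\|\bb U'\|_2^2+\|\bb U\|_4^4+\alpha|u_1(0)|^2 .$$

Put $\gamma=-\alpha/N$. When $\alpha<0$, the vertex traps the standing waves $e^{i\omega t}\bb\Phi_\omega$, where $\bb\Phi_\omega=(\varphi_\omega)_{k=1}^N$ and
$$\varphi_\omega(x)=\sqrt\omega\,\csch\Big(\sqrt\omega\,x+\coth^{-1}\frac{\gamma}{\sqrt\omega}\Big),\qquad 0<\omega<\gamma^2 .$$
We add the endpoints $\varphi_0(x)=(x+1/\gamma)^{-1}$ and $\varphi_{\gamma^2}=0$ to this family. Orbital stability was proved by Kaminaga and Ohta \cite{KO} on the line, and by Angulo Pava and Goloshchapova \cite[Theorem 1.3]{AG} on $\mathcal G$ for $0<\omega<\gamma^2$. More general graphs are treated in \cite{DGS}. The soliton resolution conjecture predicts much more: \emph{every} solution should settle down to one of these waves while the rest of it disperses.

The known results in this direction are of three kinds. The first are perturbative. Small solutions on the line were studied by Masaki, Murphy and Segata \cite{MMS1} for quintic and higher powers, and by Cuccagna and Maeda \cite{CM} for general nonlinearities. The paper \cite{CM} also gives integrated local decay of large solutions when $\alpha>0$. Neighborhoods of large standing waves were considered under spectral hypotheses in \cite{LZ,MMS2}.

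The second kind relies on integrability. Solutions with $u_1=\dots=u_N$ solve the Robin problem on $\R_+$, to which inverse scattering applies. Deift and Park \cite{DP} treated the focusing case in this way. Lee and Lenells \cite{LL} obtained precise asymptotics in the defocusing case for data in the weighted space $H^{1,1}$. For $\alpha<0$ their result is unconditional near a standing wave, and otherwise it assumes the solvability of a Riemann--Hilbert problem. Without the symmetry, \eqref{NLS} is not known, or expected, to be integrable.

The third kind concerns large solutions of defocusing equations with a trapping potential. Tao \cite{Tao}, in high dimensions, and Soffer and Stewart \cite{SS}, on the line and for powers above five, split the solution into a free wave and a (weakly) localized part. These results do not identify the localized part with a standing wave.

We make this identification for all solutions of \eqref{NLS}.

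\begin{theorem}\label{main}
Let $N\geq1$, $\bb U_0\in\EE$, and let $\bb U(t)$ be the solution of \eqref{NLS} with $\bb U(0)=\bb U_0$.
\begin{itemize}
\item[$(i)$] If $\alpha<0$, then there are $\omega_+\in[0,\gamma^2]$ and a real $C^1$-function $\vartheta$ with $\vartheta'(t)\to\omega_+$ such that
\begin{equation}\label{conv}
\bb U(t)-e^{i\vartheta(t)}\bb\Phi_{\omega_+}\longrightarrow0\quad\text{in } L^\infty(\mathcal G)\text{ and in }H^1_{\rm loc}(\mathcal G)\quad\text{as }t\to+\infty .
\end{equation}
Moreover,
\begin{equation}\label{freq}
\gamma-\frac{Q(\bb U_0)}N\leq\sqrt{\omega_+}\leq\Big(\gamma^3+\frac{3E(\bb U_0)}N\Big)^{1/3}.
\end{equation}
\item[$(ii)$] If $\alpha\geq0$, then $\bb U(t)\to0$ in the same sense.
\end{itemize}
\end{theorem}

By interpolation, \eqref{conv} holds in $L^q(\mathcal G)$ for every $q>2$. It cannot hold in $L^2(\mathcal G)$ in general, because $Q(\bb\Phi_\omega)\leq N\gamma$. We do not obtain a rate of convergence or an asymptotic profile for the radiation. The theorem has the following consequences.

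\begin{theorem}\label{cor}
Let $\alpha<0$.
\begin{itemize}
\item[$(i)$] Every standing wave, including the threshold wave $\bb\Phi_0$, is asymptotically stable: \eqref{conv} holds, and $\omega_+\to\omega$ as $\bb U_0\to\bb\Phi_\omega$ in $\EE$.
\item[$(ii)$] If $E(\bb U_0)<0$, then the limiting standing wave is nonzero.
\item[$(iii)$] There are no breathers: a nonzero solution whose forward orbit is precompact in $\EE$ is a standing wave.
\end{itemize}
\end{theorem}

The proof combines monotonicity with a Liouville theorem, a scheme due to Martel and Merle \cite{MM}. Integrability is used only inside the edges, where it holds whatever happens at the vertex.

In Section \ref{far} we show that the weak limits of $\bb U(t)$ are uniformly localized and all have the same energy. We use exterior Morawetz and interaction Morawetz estimates, as in \cite{SS} (see \cite{CGT,PV} for the latter on the line). We also use local smoothing derived from a conservation law with a spectral parameter, an idea of \cite{HKV}.

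Section \ref{bound} contains the main new ingredient, the bound $|u|^2\leq5/(4x^2)$. We attach to $u$ a solution of the free equation by a variant of the dressing method \cite{ZS2}. It is built on the Lax operator $\partial-u\partial^{-1}\bar u$ known from \cite{KSS}, and it needs no scattering data. As in the work of Komech and Komech \cite{KK}, the absence of radiation restricts the time spectrum of this free solution. We can therefore continue it to imaginary time and use the positivity of the heat kernel.

In Section \ref{rigid} the bound is inserted in a Morawetz identity, first for $u_k-u_l$ and then for a nonlinear Darboux transform of $u_1$. Linear Darboux transforms were combined with virial estimates in \cite{KMM}, and nonlinear ones play a similar role for self-dual equations \cite{KKO}.

\begin{notation}
The letter $u$ stands for any one component of a solution, and
$$\rho=|u|^2,\qquad j=\im(\bar uu_x),\qquad M(t,x)=\int_x^\infty\rho(t,y)\,dy .$$
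Spatial integrals without limits are over $\R_+$. We write $\langle f,g\rangle=\int f\bar g$, and $\|\cdot\|$ is the $L^2$-norm. The spatial Fourier transform is unitary. Convergence in $H^1_{\rm loc}(\mathcal G)$ means convergence of all components in $H^1(0,R)$ for every $R$. For a bounded function $G(t)$ we set
$$\osc G=\limsup_{t\to+\infty}G(t)-\liminf_{t\to+\infty}G(t).$$
Finally, $\mathcal S=\{e^{i\vartheta}\bb\Phi_\omega:\vartheta\in\R,\ 0\leq\omega\leq\gamma^2\}$ if $\alpha<0$, and $\mathcal S=\{0\}$ if $\alpha\geq0$.
\end{notation}

\section{Preliminaries}
\subsection{Well-posedness}
For $\bb U_0\in\EE$, equation \eqref{NLS} has a unique solution in $C(\R,\EE)\cap C^1(\R,\EE')$. It depends continuously on $\bb U_0$ and conserves $Q$ and $E$ (see \cite[Section 2.1]{AG}). Since $|u(0)|^2\leq2\|u\|\|u'\|$, its $H^1$-norm is bounded in terms of $\|\bb U_0\|_{H^1}$. By the equation and interpolation, each component is then uniformly continuous on $\R\times\R_+$.

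\begin{lemma}\label{wp}
\begin{itemize}
\item[$(i)$] If $\bb U_0\in D_\alpha$, then $\bb U\in C(\R,D_\alpha)\cap C^1(\R,L^2(\mathcal G))$. We call such solutions regular.
\item[$(ii)$] If $\bb U_n,\bb U$ are solutions, $\bb U_n(0)\rightharpoonup\bb U(0)$ in $\EE$ and $t_n\to t$, then $\bb U_n(t_n)\rightharpoonup\bb U(t)$ in $\EE$.
\end{itemize}
\end{lemma}
\begin{proof}
By Gronwall's lemma, two weak solutions bounded in $\EE$ satisfy $\|\bb U(t)-\bb V(t)\|\leq e^{C|t|}\|\bb U(0)-\bb V(0)\|$. If $\bb U_0\in D_\alpha$, we apply this to time translates and find that $|\bb U|^2\bb U$ is locally Lipschitz in $t$ with values in $L^2$. Duhamel's formula then gives $(i)$. In $(ii)$, the Ascoli theorem provides subsequential weak limits, locally uniformly in $t$. They solve \eqref{NLS}, so they equal $\bb U$ by the same inequality.
\end{proof}

On each edge we have $\rho_t=-2j_x$, $M_t=2j$ and $j_t=-\partial_x(2|u_x|^2+\rho^2-\frac12\rho_{xx})$. Hence, for a weight $a(t,x)$ vanishing near $x=0$,
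\begin{equation}\label{virial}
\frac d{dt}\int aj=\int\Big(a_tj+a_x(2|u_x|^2+\rho^2)+\tfrac12a_{xx}\rho_x\Big).
\end{equation}
If instead $a=x$ near $x=0$, the sum of \eqref{virial} over the edges holds with the extra term $\alpha|u_1(t,0)|^2$ on the right. All such identities, and the inequalities derived from them, are proved for regular solutions. In integrated form they extend to all solutions, since $D_\alpha$ is dense in $\EE$.

\subsection{Standing waves}
\begin{lemma}\label{sw}
\begin{itemize}
\item[$(i)$] Let $\gamma>0$ and $0\leq\omega\leq\gamma^2$. Then
$$Q(\bb\Phi_\omega)=N(\gamma-\sqrt\omega),\qquad E(\bb\Phi_\omega)=-\tfrac N3(\gamma^3-\omega^{3/2}).$$
Every element of $\EE$ with this mass and this energy has the form $e^{i\vartheta}\bb\Phi_\omega$.
\item[$(ii)$] Let $\gamma\in\R$, $u\in H^1(\R_+)$ and $\beta(x)=\gamma-\int_0^x|u|^2$. If $u'+\beta u=0$, then $(u)_{k=1}^N\in\mathcal S$.
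\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Let $\beta_\omega'=\omega-\beta_\omega^2$ and $\beta_\omega(0)=\gamma$. Then $\varphi_\omega'=-\beta_\omega\varphi_\omega$, $\varphi_\omega^2=-\beta_\omega'$ and $\beta_\omega(\infty)=\sqrt\omega$. Taking $\beta_\omega$ as the variable of integration gives the two values. For $\bb V=(v_k)\in\EE$, an integration by parts gives
$$E(\bb V)+\omega Q(\bb V)=\sum_{k=1}^N\int\Big(|v_k'+\beta_\omega v_k|^2+(|v_k|^2-\varphi_\omega^2)^2-\varphi_\omega^4\Big).$$
If the left side has the same value as at $\bb\Phi_\omega$, both squares vanish, so $v_k=e^{i\vartheta_k}\varphi_\omega$. The phases agree by continuity at the vertex.

$(ii)$ Let $u\neq0$. Since $u=u(0)\exp(-\int_0^x\beta)$ is in $L^2$, we have $0\leq\beta(\infty)<\gamma$. The function $\beta^2-|u|^2$ is constant, equal to $\omega:=\beta(\infty)^2$. Thus $\beta'=\omega-\beta^2$, so $\beta=\beta_\omega$ and $u=e^{i\vartheta}\varphi_\omega$.
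\end{proof}

\section{The behavior of solutions far from the vertex}\label{far}
Fix a solution $\bb U$, and let $\Omega$ be the set of weak limits in $\EE$ of the sequences $\bb U(t_n)$ with $t_n\to+\infty$. In the weak topology $\Omega$ is a nonempty compact metrizable space. By Lemma \ref{wp} the flow acts on it continuously. In this section the constants depend only on $\sup_t\|\bb U(t)\|_{H^1}$. Our goal is the next theorem.

\begin{theorem}\label{limitset}
\begin{itemize}
\item[$(i)$] If $t_n\to+\infty$ and $x_n\to\infty$, then $u_k(t_n,x_n)\to0$ for all $k$.
\item[$(ii)$] Every component $u$ of a solution with data in $\Omega$ satisfies
\begin{equation}\label{H1}
M(t,R)+\int_t^{t+R^2}\!\!\int_R^\infty|u_x|^2\,dx\,ds\leq\frac CR,\qquad t\in\R,\ R\geq1 .
\end{equation}
\item[$(iii)$] The energy takes a single value $E_\infty\leq E(\bb U_0)$ on $\Omega$. If $t_n\to+\infty$ and $\bb U(t_n)$ converges weakly in $\EE$, then it converges in $H^1_{\rm loc}(\mathcal G)$.
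\end{itemize}
\end{theorem}

\subsection{Monotonicity framework}
For $G\in C^1(\R\times[1,\infty))$ put
$$\TT G=\partial_tG-R^{-1}|\partial_RG| .$$
Note that $\TT(G_1+G_2)\geq\TT G_1+\TT G_2$.

\begin{lemma}\label{lens}
Let $b>2$ and $\TT G\geq-CR^{-b}$. Then $G(t_2,R)\geq G(t_1,R)-C'R^{2-b}$ for all $t_1\leq t_2$. For bounded $G$ this inequality implies $\osc G(\cdot,R)\leq C'R^{2-b}$.
\end{lemma}
\begin{proof}
Let $R(t)^2=R^2+2\min\{t-t_1,t_2-t\}$. Then $|\dot R(t)|=1/R(t)$, so $\frac d{dt}G(t,R(t))\geq-CR(t)^{-b}$. Integrate over $[t_1,t_2]$.
\end{proof}

Fix $\theta\in C^\infty(\R)$, positive on $(1,2)$ and zero elsewhere, with $\int\theta^2=1$. Let
$$\chi(x)=\int_0^x\theta^2,\qquad\chi_R(x)=\chi(x/R),\qquad\theta_R(x)=R^{-1/2}\theta(x/R).$$
Thus $\partial_x\chi_R=\theta_R^2$ and $\partial_R\chi_R=-(x/R)\theta_R^2$. A nonnegative $f\in C^2(\R)$ satisfies $|f'|^2\leq2\|f''\|_\infty f$. Therefore $\sqrt\chi$ is Lipschitz and $|(\theta_R^2)''|\leq CR^{-5/2}\theta_R$. On a fixed edge we define
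$$P(t,R)=\int\chi_Rj,\qquad\DD(t,R)=\int\theta_R^2(|u_x|^2+\rho^2),\qquad\DD_*=\DD+R^{-3}.$$

\subsection{The momentum}
By \eqref{virial} and H\"older's inequality, $\partial_tP\geq\DD-CR^{-2}\DD^{1/2}$ and $|\partial_RP|\leq2\DD^{3/4}$. Hence
\begin{equation}\label{TP}
\TT P\geq\tfrac12\DD-CR^{-4}.
\end{equation}
We apply Lemma \ref{lens}, and then integrate \eqref{TP} at fixed $R$. This gives
\begin{equation}\label{oscP}
\osc P(\cdot,R)+\limsup_{t\to+\infty}\int_t^{t+R^2}\DD(s,R)\,ds\leq CR^{-2}.
\end{equation}

\noindent{\it Proof of Theorem \ref{limitset}$(i)$.}
Let $I=\int aj$ with $a=\chi_R\,(Q(\bb U_0)-M)$. In \eqref{virial}, the terms in which $\chi_R$ is not differentiated add up to
$$\int\chi_R\big(2\rho|u_x|^2-2j^2+\rho^3+\tfrac12\rho_x^2\big)=\int\chi_R(\rho_x^2+\rho^3).$$
The other terms are $O(\DD+R^{-3/2}\DD^{1/2})$, and $|\partial_RI|\leq C\DD^{3/4}$. So, for a large constant $A$,
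$$\TT(I+AP)\geq\int\chi_R\rho^3-CR^{-3}.$$
As above, this yields $\limsup_{t\to+\infty}\int_t^{t+1}\int\chi_R\rho^3\leq C/R$. Since $u$ is uniformly continuous, $(i)$ follows. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{limitset}$(ii)$.}
Let $R\geq2$. Using \eqref{oscP} for finitely many radii comparable to $R$, we get
\begin{equation}\label{shell}
\limsup_{t\to+\infty}\int_t^{t+R^2}\!\!\int_R^{8R}(|u_x|^2+\rho^2)\leq\frac CR .
\end{equation}
The function $\eta(x)=2\int_{x/2}^x(\chi(y)-\chi(y/2))\,dy$ is nonnegative, supported in $[1,8]$, and positive on $[2,4]$. For $q(t)=\int\eta(x/R)\rho$ we have
$$q'(t)=\frac2R\big(2P(t,R)-3P(t,2R)+P(t,4R)\big),$$
so $\osc q'\leq CR^{-3}$. As $q$ is bounded, $\liminf q'\leq0\leq\limsup q'$. Hence $\limsup|q'|\leq CR^{-3}$. By \eqref{shell} and the Cauchy--Schwarz inequality, the mean of $q$ over $[t,t+R^2]$ is at most $C/R$ for large $t$. Therefore $\limsup q\leq C/R$.

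This bound and \eqref{shell} pass to weak limits. Summing over dyadic shells gives \eqref{H1} for $R\geq4$. For $1\leq R\leq4$ it follows from the $H^1$-bound. \hfill$\square$

\subsection{The energy}
The energy flux contains three derivatives, so $\DD$ does not control it. We use one more family of conservation laws.

Let $\Pi_\kappa f(x)=\kappa\int_x^\infty e^{-\kappa(y-x)}f(y)\,dy$. This operator has norm at most one on $L^2(\R_+)$ and on $H^1(\R_+)$. On the line it is the Fourier multiplier $\kappa/(\kappa-i\xi)$. If $\kappa_0$ is large and $\kappa\geq\kappa_0$, the contraction principle gives a unique solution of
$$h=\Pi_\kappa(u-\kappa^{-2}\bar uh^2)$$
with $\|h\|_{H^1}\leq2\sup_t\|u\|_{H^1}$. It depends continuously on $u$. Put $p=\kappa(h-u)$. Then $h_x=p+\bar uh^2/\kappa$, that is,
\begin{equation}\label{peq}
\kappa(p-u_x)=p_x-\bar uh^2 .
\end{equation}
In particular $\|p\|\leq C$. As $\kappa\to\infty$, $h\to u$ and $p\to u_x$ in $L^2$. The following identity is checked in the Appendix.

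\begin{lemma}\label{law}
For a regular solution, $Z_\kappa=\bar u_xp+(\bar uh)^2$ satisfies $\partial_tZ_\kappa=i\partial_xF$, where
$$F=2\kappa\bar u_x(p-u_x)-\partial_x(\bar u_xp)+\bar u^2p(h+u).$$
\end{lemma}

\begin{proposition}\label{energy}
For $R\geq1$ we have $\osc\int\chi_R(|u_x|^2+\rho^2)\leq C/R$.
\end{proposition}
\begin{proof}
\emph{Step 1: the density.} Let $\sigma$ be a bounded real Lipschitz function vanishing near $0$, and let $[\sigma]=\|\sigma u_x\|+\|\sigma\rho\|+\|\sigma'\|_\infty$. We extend products with $\sigma$ by zero to $\R$. By \eqref{peq},
$$\sigma p=\Pi_\kappa(\sigma u_x)-\kappa^{-1}\Pi_\kappa(\sigma\bar uh^2+\sigma'p).$$
Also $\bar uh=\rho+\bar up/\kappa$. Enlarging $\kappa_0$ if necessary, we obtain
\begin{equation}\label{weight}
\|\sigma p\|\leq C[\sigma],\qquad\|\sigma p-\Pi_\kappa(\sigma u_x)\|_{L^2(\R)}\leq C[\sigma]/\kappa .
\end{equation}
Since $|\im(\bar uh)^2|\leq C\rho|p|/\kappa$, it follows that
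$$\im\int\sigma^2Z_\kappa=\int_\R\frac{\kappa\xi}{\kappa^2+\xi^2}|\widehat{\sigma u_x}|^2d\xi+O([\sigma]^2/\kappa).$$
Consequently,
\begin{equation}\label{dens}
\sup_{\kappa\geq\kappa_0}\Big|\int\sigma^2Z_\kappa\Big|+\int_{\kappa_0}^\infty\Big|\im\int\sigma^2Z_\kappa\Big|\frac{d\kappa}\kappa\leq C[\sigma]^2 .
\end{equation}
We have $[\sigma]\leq C$ for $\sigma=\sqrt{\chi_R}$. We have $[\sigma]^2\leq C\DD_*$ for $\sigma=\theta_R$ and for $\sigma=\sqrt{x/R}\,\theta_R$.

\emph{Step 2: the flux.} Put $r=u_x-p$. By \eqref{peq},
$$-\re F=2\kappa|r|^2+\partial_x\re(\bar rp)+\re\big(2\bar p\bar uh^2-\bar u^2p(h+u)\big).$$
The last term vanishes when $h$ is replaced by $u$, so it is $O(|p|^2/\kappa)$. Moreover,
$$\im F=2\kappa\im(\bar u_xp)-\partial_x\im(\bar u_xp)+O(\rho|p|).$$
Let $Y_\kappa(t,R)=\int\chi_RZ_\kappa$ and $g=\theta_Ru_x$. Then $\partial_tY_\kappa=-i\int\theta_R^2F$. We integrate the derivative terms by parts and use
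$$2\int|\theta_R\theta_R'rp|\leq\kappa\|\theta_Rr\|^2+\frac{C}{\kappa R^3},\qquad\|\theta_Rr\|^2\geq\frac12\|g-\Pi_\kappa g\|_{L^2(\R)}^2-\frac{C\DD_*}{\kappa^2}.$$
Together with \eqref{weight}, this gives
$$\partial_t\im Y_\kappa\geq\frac\kappa2\int_\R\frac{\xi^2|\hat g|^2}{\kappa^2+\xi^2}d\xi-\frac{C\DD_*}\kappa,\qquad|\partial_t\re Y_\kappa|\leq2\int_\R\min\{|\xi|,\kappa\}|\hat g|^2d\xi+C\DD_* .$$

\emph{Step 3.} For $\Lambda>\kappa_0$ define
$$G_\pm=\pm\re Y_\Lambda+6\int_{\kappa_0}^\Lambda\im Y_\kappa\,\frac{d\kappa}\kappa+AP .$$
We have $\int_{\kappa_0}^\Lambda\xi^2(\kappa^2+\xi^2)^{-1}d\kappa\geq\frac\pi4\min\{|\xi|,\Lambda\}-\kappa_0$, and $3\pi/4>2$. By \eqref{dens}, the $R$-derivative of the first two terms of $G_\pm$ is $O(\DD_*)$. Thus Step 2 and \eqref{TP} give $\TT G_\pm\geq-CR^{-3}$ for large $A$, with $A$ and $C$ independent of $\Lambda$. By Lemma \ref{lens},
$$G_\pm(t_2,R)\geq G_\pm(t_1,R)-C/R,\qquad t_1\leq t_2 .$$
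We extend this to all solutions by density, and then let $\Lambda\to\infty$. By \eqref{dens} the functions $G_\pm$ have bounded pointwise limits. These limits have oscillation at most $C/R$, and half of their difference is $\int\chi_R(|u_x|^2+\rho^2)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{limitset}$(iii)$.}
Let $E_R(\bb V)=E(\bb V)-\sum_k\int\chi_R(|v_k'|^2+|v_k|^4)$, which is nondecreasing in $R$. By Proposition \ref{energy},
$$E_\infty:=\lim_{R\to\infty}\limsup_{t\to+\infty}E_R(\bb U(t))=\lim_{R\to\infty}\liminf_{t\to+\infty}E_R(\bb U(t))\leq E(\bb U_0).$$
Let $\bb U(t_n)\rightharpoonup\bb V(0)$, where $\bb V(t)$ is a solution. Take $R'>2R$ and the compactly supported weight
$$a(x)=\int_0^x(1-\chi_R)-c_R\chi_{R'}(x),\qquad c_R=\int(1-\chi_R).$$
Write \eqref{virial} for $\bb U(t_n+\cdot)$ and for $\bb V$, summed over the edges and integrated over $[0,1]$. All terms other than the kinetic one converge, because weak convergence in $H^1$ implies locally uniform convergence. So the kinetic term converges too. By \eqref{oscP},
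$$\limsup_{n\to\infty}\int_0^1\!\!\int(1-\chi_R)\big(|\bb U'(t_n+t)|^2-|\bb V'(t)|^2\big)\leq\frac{Cc_R}{R'^2}.$$
Letting $R'\to\infty$ and using weak lower semicontinuity, we get
$$\int_0^1E_R(\bb U(t_n+t))\,dt\to\int_0^1E_R(\bb V(t))\,dt .$$
Now $R\to\infty$ gives $E(\bb V(0))=E_\infty$. Finally,
$$\limsup_{n\to\infty}\int(1-\chi_R)|\bb U'(t_n)-\bb V'(0)|^2\leq E_\infty-E_R(\bb V(0)).$$
The left side is nondecreasing in $R$, while the right side tends to $0$. So the left side vanishes for every $R$. \hfill$\square$

\section{A universal pointwise bound}\label{bound}
The vertex condition plays no role in the estimates of this section. We fix $\eps=1/100$ and allow the constants to depend on $u$.

\begin{theorem}\label{pointwise}
Let $u$ be a component of a solution of \eqref{NLS}. Assume \eqref{H1}, and assume that
\begin{gather}
\int_R^\infty|u_x(0,x)|^2dx+T^{-1-\eps}\int_{-T}^T\!\int_R^\infty|u_x|^2\,dx\,dt\leq CR^{\eps-3},\qquad R,T\geq1,\label{H2}\\
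\liminf_{R\to\infty}\frac1{\log R}\int_1^RM(0,x)\,dx\leq1 .\label{H3}
\end{gather}
Then $|u(0,x)|^2\leq\dfrac5{4x^2}$ for all $x>0$.
\end{theorem}

The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, $\alpha\mapsto\lambda\alpha$ preserves the hypotheses, with new constants. So it suffices to treat $x=1$. We may assume $M(0,1)>0$, since otherwise $u(0,1)=0$.

\subsection{Reduction to the free equation}
For $f,g\in L^2(\R_+)$ let $K(f,g)$ be the Volterra operator
$$K(f,g)\phi(y)=f(y)\int_y^\infty\bar g\phi .$$
Its norm is at most $\|f\|\|g\|$. At each time $t$ we define
$$L=\partial+K(u,u),\qquad v=Lu=u_x+Mu,\qquad B=K(v,u)-K(u,v),$$
where $L$ has domain $H^1(\R_+)$. The next lemma is also checked in the Appendix.

\begin{lemma}\label{lax}
For a regular solution, $\partial_tL=i[L,B]$ and $u_t+iBu=iLv$.
\end{lemma}

\begin{proposition}\label{linear}
Let $W(t,x)=\int_x^\infty|v(t,y)|^2dy$. There are functions $\psi$ and $n\geq0$ on $\R\times[0,\infty)$, with $\psi,\psi_x$ continuous and $n\in C^1$, such that $i\psi_t+\psi_{xx}=0$ for $x>0$ in the sense of distributions, and
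\begin{equation}\label{rel}
n_x=|\psi|^2\leq Mn,\qquad|\psi_x|^2\leq Wn,\qquad|n_t|\leq4\sqrt{MW}\,n .
\end{equation}
At the point $(t,x)=(0,1)$ we have
\begin{equation}\label{val}
n=\psi=M,\qquad2\re\psi_x=M^2-\rho .
\end{equation}
\end{proposition}
\begin{proof}
The adjoint $L^*=-\partial+K(u,u)^*$ has domain $H^1_0(\R_+)$. It is a bounded perturbation of the generator of the right shifts $\tau_x$, and $K(u,u)^*$ preserves each subspace $L^2(x,\infty)$. Hence $e^{xL^*}=\tau_xA(x)$, where
$$A'(x)=\tau_x^*K(u,u)^*\tau_xA(x),\qquad A(0)={\rm Id}.$$
This equation has bounded coefficients, so $A(x)$ is invertible. Thus $e^{xL^*}$ maps $L^2(\R_+)$ bijectively onto $L^2(x,\infty)$.

Choose $\phi(0,0)\in L^2(\R_+)$ with $e^{L(0)^*}\phi(0,0)=u(0)1_{(1,\infty)}$. Let $\phi(t,0)$ solve $\partial_t\phi=-iB(t)^*\phi$, and set
$$\phi(t,x)=e^{xL(t)^*}\phi(t,0)\in L^2(x,\infty),\qquad\psi=\langle u(t),\phi(t,x)\rangle,\qquad n=\|\phi(t,x)\|^2 .$$
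We have $\psi_x=\langle v,\phi\rangle$. Since $K(u,u)+K(u,u)^*=\langle\cdot,u\rangle u$, we also have $n_x=|\psi|^2$.

Suppose first that the solution is regular. Then $B$ maps $L^2$ to $H^1$, and Lemma \ref{lax} gives
$$\partial_te^{xL}=i\int_0^xe^{(x-y)L}[L,B]e^{yL}dy=i[e^{xL},B].$$
Taking adjoints, we find $\partial_t\phi(t,x)=-iB^*\phi(t,x)$ for all $x$. Hence
$$\psi_t=\langle u_t+iBu,\phi\rangle=i\langle Lv,\phi\rangle=i\psi_{xx},\qquad n_t=2\im\langle B^*\phi,\phi\rangle .$$
The vector $\phi$ depends continuously on $u\in C(\R,H^1)$, locally uniformly in $(t,x)$. So the equation for $\psi$ and the formula for $n_t$ hold for all solutions.

The inequalities in \eqref{rel} follow from the Cauchy--Schwarz inequality, because $\phi$ is supported in $[x,\infty)$. Finally, \eqref{val} follows from $2\re\int_x^\infty v\bar u=M^2-\rho$.
\end{proof}

\subsection{A Harnack-type inequality}
\begin{proposition}\label{harnack}
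Under the hypotheses of Theorem \ref{pointwise},
$$2|\psi|^2+|\psi-\psi_x|^2\leq3n\qquad\text{at }(t,x)=(0,1).$$
\end{proposition}
\begin{proof}
\emph{Step 1: growth of $n$.} We have $W\leq2\int_x^\infty|u_x|^2+\frac23M^3$. So \eqref{H1} and \eqref{H2} remain true with $W(t,R)$ in place of $\int_R^\infty|u_x|^2$. For $R\geq1$ we have $n(0,R)\geq n(0,1)>0$, and \eqref{rel} gives
\begin{equation}\label{slow}
\Big|\log\frac{n(t,R)}{n(0,R)}\Big|\leq C\min\{1,(1+|t|)R^{2\eps-2}\},\qquad|t|\leq R^2 .
\end{equation}
Also $n(0,R)\leq n(0,1)\exp\int_1^RM(0,x)\,dx$, and $n$ is nondecreasing in $x$. By \eqref{H1} and \eqref{rel} there is an integer $\ell$ such that
\begin{equation}\label{poly}
n+|\psi|+|\psi_x|\leq C(1+|t|+x)^\ell .
\end{equation}
By \eqref{H3} there is a sequence of radii $R\to\infty$ for which
\begin{equation}\label{good}
n(t,x)\leq CR^{1+\eps},\qquad|t|\leq R^2,\ 0\leq x\leq2R .
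\end{equation}
From now on $R$ runs through this sequence.

\emph{Step 2: $\psi$ has no negative time frequencies.} Fix $y>0$ and $b\in C_c^\infty(-\infty,0)$. The function
$$\Xi(t,x)=\int e^{i\tau t}\,\frac{\sin(\sqrt{-\tau}\,(x-y))}{\sqrt{-\tau}}\,b(\tau)\,d\tau$$
solves $i\Xi_t+\Xi_{xx}=0$ on $\R^2$, and its norm in $L^2(\R_x)$ is finite and constant. By nonstationary phase there is $C_0$ such that $|\Xi|\leq C_m|t|^{-m}$ for every $m$ when $|t|\geq C_0R$ and $0\leq x\leq2R$.

The Wronskian $\int_\R(\psi\bar\Xi_x-\psi_x\bar\Xi)\,dt$ does not depend on $x>0$. We evaluate it at $x=y$, and we also average it against $\theta_R^2$. This gives
$$\int_\R\psi(t,y)\,\overline{\Xi_x(t,y)}\,dt=-\iint\big(2\theta_R^2\psi_x+(\theta_R^2)'\psi\big)\bar\Xi\,dx\,dt .$$
The region $|t|\geq C_0R$ contributes $o(1)$ by \eqref{poly}. By \eqref{rel}, \eqref{good} and \eqref{H2}, the rest is at most
$$CR^{-1/2}R^{(1+\eps)/2}\int_{|t|\leq C_0R}\big(W(t,R)^{1/2}+R^{-3/2}\big)dt\leq CR^{(3\eps-1)/2}\to0 .$$
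Since $\Xi_x(t,y)=\int e^{i\tau t}b(\tau)\,d\tau$, the Fourier transform of $\psi(\cdot,y)$ is supported in $[0,\infty)$.

It follows that the Poisson integral of $(t+i)^{-\ell-2}\psi(t,x)$ is bounded and holomorphic in $\im t>0$. Thus $\psi$ extends continuously to $\im t\geq0$, $x\geq0$, with polynomial growth, and the extension is holomorphic in $t$. It satisfies the same equation, by uniqueness of holomorphic extension. Hence
$$\Psi(s,x)=\psi(is,x)\quad\text{satisfies}\quad\Psi_s+\Psi_{xx}=0,\qquad s,x>0 .$$

\emph{Step 3: a bound at imaginary times.} Let $S=R^{3/4}$ and $R'\in\{R,2R\}$. For real $t$ we have $\int_0^{R'}|\psi|^2\leq n(t,R')$, because $n(t,0)\geq0$. The logarithm of the norm of a bounded holomorphic vector function is at most the Poisson integral of its boundary values, and $\log|t+i|$ equals its own Poisson integral. So, for $0<s\leq S$,
$$\log\frac{\|\Psi(s)\|^2_{L^2(0,R')}}{n(0,R')}\leq\frac1\pi\int_\R\frac s{s^2+t^2}\log\frac{n(t,R')}{n(0,R')}\,dt\leq CSR^{2\eps-2}\log R .$$
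Here we used \eqref{slow} for $|t|\leq R^2$ and \eqref{poly} for $|t|>R^2$. In view of \eqref{good},
\begin{equation}\label{imag}
\sup_{0\leq s\leq S}\|\Psi(s)\|^2_{L^2(0,R')}\leq n(0,R')+o(1).
\end{equation}

\emph{Step 4: the heat kernel.} Let $X=L^2(0,R)$, $f=\psi(0,\cdot)$ and $\zeta(x)=f(x+\cdot)\in X$. For each $y\geq0$, the function $\Psi(S-s,x+y)$ is a continuous, polynomially bounded solution of the heat equation on $[0,S]\times[0,\infty)$. The representation formula for the Dirichlet problem gives
$$\zeta(x)=\int_0^S\Gamma_0(s,x)\Psi(s,\cdot)\,ds+e(x),\qquad\Gamma_0(s,x)=\frac{x\,e^{-x^2/4s}}{\sqrt{4\pi s^3}},$$
where
$$e(x)=\int_0^\infty\big(\Gamma(x-x')-\Gamma(x+x')\big)\Psi(S,x'+\cdot)\,dx',\qquad\Gamma(x)=\frac{e^{-x^2/4S}}{\sqrt{4\pi S}} .$$
In particular, $f$ is smooth on $(0,\infty)$. We use \eqref{imag} with $R'=2R$ for $x'\leq R$, and the Gaussian decay for $x'>R$. This gives
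$$\|e'''(x)\|_X\leq CS^{-3/2}R^{(1+\eps)/2},\qquad|x|\leq1 .$$
Since $e$ is odd, $e(1)-e'(1)$ and $e''(1)$ obey the same bound.

Consider the probability measure $d\nu=\Gamma_0(s,1)\,ds$ on $\R_+$ and the function $z=1/(2s)$. Under $\nu$, $z$ is distributed as the square of a standard Gaussian variable. So $\int z\,d\nu=1$ and $\int z^2d\nu=3$, and the functions $1$ and $(z-1)/\sqrt2$ are orthonormal. At $x=1$,
$$(1-\partial_x)\Gamma_0=z\Gamma_0,\qquad(\partial_x^2-2\partial_x+2)\Gamma_0=z(z-1)\Gamma_0 .$$
Bessel's inequality for the $X$-valued function $z\Psi1_{s\leq S}$, together with \eqref{imag}, gives
$$\Big\|\int_0^Sz\Psi\,d\nu\Big\|_X^2+\frac12\Big\|\int_0^Sz(z-1)\Psi\,d\nu\Big\|_X^2\leq3n(0,R)+o(1).$$
Adding the contributions of $e$ changes the left side by $O(S^{-3/2}R^{1+\eps})=O(R^{\eps-1/8})$. Therefore
\begin{equation}\label{bessel}
\int_1^{R+1}\Big(|f-f'|^2+\frac12|f''-2f'+2f|^2\Big)dx\leq3n(0,R)+o(1).
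\end{equation}

\emph{Step 5.} Let $H=2|f|^2+|f-f'|^2$. The integrand in \eqref{bessel} equals
$$3|f|^2+|f'|^2+\tfrac12|f''|^2-H' .$$
We drop the two middle terms and use $|f|^2=n_x(0,\cdot)$. This gives
$$H(1)\leq3n(0,1)+H(R+1)-3\int_R^{R+1}|f|^2dx+o(1).$$
On $[R,R+1]$ we have $|f|\leq CR^{\eps/2}$ and $|f'|\leq CR^{\eps-1}$, by \eqref{rel}, \eqref{good}, \eqref{H1} and \eqref{H2}. Hence $H(R+1)-3\int_R^{R+1}|f|^2\to0$, and $H(1)\leq3n(0,1)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{pointwise}.}
At $(0,1)$ put $d=\re(\psi-\psi_x)$. By \eqref{val}, $d=M+\frac12(\rho-M^2)$. By Proposition \ref{harnack}, $d^2\leq3M-2M^2$. Since $2d\leq1+d^2$,
$$\rho=M^2-2M+2d\leq1+M-M^2\leq\frac54 .\eqno\square$$

\section{Rigidity and the convergence to standing waves}\label{rigid}
Let $\mu$ be a Borel probability measure on $\Omega$ that is invariant under the flow, and let $\Ex$ denote integration with respect to $\mu$. In Subsections \ref{mean} and \ref{mor}, $u_1,\dots,u_N$ are the components of the solution whose data are distributed according to $\mu$. By invariance, the time derivative of a bounded functional has mean zero whenever it is integrable.

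\begin{theorem}\label{liouville}
Every such measure is concentrated on $\mathcal S$.
\end{theorem}

\subsection{Decay of typical solutions}\label{mean}
\begin{lemma}\label{meanlem}
For $x>0$ we have $\Ex\rho(x)\leq x^{-2}$ and $\Ex\int_x^\infty|u_x|^2\leq2x^{-3}$.
\end{lemma}
\begin{proof}
Let $\varrho=\Ex\rho$. By \eqref{virial}, the distribution $\Ex(4|u_x|^2+2\rho^2)-\varrho''$ is constant on $\R_+$. The constant is zero, since $\varrho$ and $\Ex(4|u_x|^2+2\rho^2)$ are integrable. So $\varrho$ is convex and decreases to zero.

By the Cauchy--Schwarz inequality, $(\varrho')^2\leq4\varrho\,\Ex|u_x|^2$ and $\varrho^2\leq\Ex\rho^2$. Hence $(\log\varrho)''\geq2\varrho$ where $\varrho>0$. If $\varrho\not\equiv0$, this convexity shows that $\varrho$ never vanishes.

Put $b=-\frac12(\log\varrho)'\geq0$. Then $(b^2-\varrho)'=2b(b'+\varrho)\leq0$, and the limit of $b^2-\varrho$ at infinity is nonnegative. So $b^2\geq\varrho$, which means $(\varrho^{-1/2})'\geq1$. This proves the first bound. The second follows from
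$$4\,\Ex\int_x^\infty|u_x|^2\leq-\varrho'(x)\leq\frac2x\,\varrho(x/2).\qedhere$$
\end{proof}

\begin{proposition}\label{as}
Almost surely, $|u_k(t,x)|^2\leq5/(4x^2)$ for all $k$, $t\in\R$ and $x>0$.
\end{proposition}
\begin{proof}
We verify the hypotheses of Theorem \ref{pointwise}. Theorem \ref{limitset} gives \eqref{H1}. By Lemma \ref{meanlem}, the sum
$$\sum_{R=1,2,4,\dots}R^{3-\eps}\Big(\int_R^\infty|u_x(0,x)|^2dx+\int_\R\int_R^\infty\frac{|u_x(t,x)|^2}{(1+|t|)^{1+\eps}}\,dx\,dt\Big)$$
has finite mean. So it is almost surely finite, which gives \eqref{H2}.

The derivative $\partial_t\int_1^RM\,dx=2\int_1^Rj\,dx$ is bounded uniformly in $R$. Hence the left side of \eqref{H3} is invariant under the flow. Suppose it exceeds $1$ on a set of positive measure. Conditioning $\mu$ on this set gives another invariant measure, for which $\Ex M(0,x)\leq1/x$ by Lemma \ref{meanlem}. This contradicts Fatou's lemma.

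Thus the bound holds almost surely at $t=0$. By invariance it holds almost surely at all rational times, and by continuity at all times.
\end{proof}

\subsection{A Morawetz inequality}\label{mor}
We identify $\mathbb C$ with $\R^2$ and write $z_1\cdot z_2=\re(\bar z_1z_2)$.

\begin{proposition}\label{morawetz}
Let $w(t,\cdot)$ and $\VV(t,\cdot)$ be given by fixed measurable functions of the state at time $t$. Assume the following.
\begin{itemize}
\item[$1)$] Almost surely, $\VV(t,x)$ is a real symmetric $2\times2$ matrix, even in $x\in\R$, with $0\leq\VV\leq\min\{C,15/(2x^2)\}$.
\item[$2)$] Almost surely, $w\in C(\R,L^2(\R))$ is odd in $x$, $\|w(t)\|\leq C$, and $iw_t+w_{xx}=\VV w$ on $\R^2$.
\item[$3)$] $\Ex\int x^{1/2}|\partial_x(J*w)|^2<\infty$ for every $J\in C_c^\infty(\R)$.
\end{itemize}
Here $C$ is deterministic. Then $w=0$ almost surely.
\end{proposition}
\begin{proof}
Let $J_\lambda$ be an even mollifier of width $\lambda\leq1$, and let $z=J_\lambda*w$. Then $z$ is smooth and odd in $x$, and
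$$iz_t+z_{xx}=\VV z+f,\qquad f=J_\lambda*(\VV w)-\VV z .$$
Since $\VV\leq C(1+|x|)^{-2}$, dominated convergence gives $\Ex\int x^{5/2}|f|^2\to0$ as $\lambda\to0$.

For $a=x^{3/2}(1-\chi_R)$ we have
$$\frac d{dt}\int a\im(\bar zz_x)=\int\Big(2a'|z_x|^2-\tfrac12a'''|z|^2+(\VV z+f)\cdot(2az_x+a'z)\Big).$$
There are no boundary terms, because $z=O(x)$ at the origin. The functional is bounded, so the right side has mean zero. By $1)$--$3)$ we may let $R\to\infty$ in this statement and take $a=x^{3/2}$.

An integration by parts shows that $\int x^{1/2}|z_x|^2=\int x^{1/2}|z_x-z/(2x)|^2$. Put
$$Y=z_x-\frac z{2x}+\frac x3\VV z .$$
Completing the square, we obtain
\begin{multline*}
\Ex\int\Big(3x^{1/2}|Y|^2+\frac3{16}x^{-3/2}|z|^2+x^{1/2}\Big(\frac52\VV-\frac{x^2}3\VV^2\Big)z\cdot z\Big)\\
=-\Ex\int f\cdot\Big(2x^{3/2}Y+x^{1/2}\Big(\frac52-\frac{2x^2}3\VV\Big)z\Big).
\end{multline*}
The matrix $\frac52\VV-\frac{x^2}3\VV^2$ is nonnegative, precisely because $0\leq x^2\VV\leq15/2$. By the Cauchy--Schwarz inequality,
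$$\Ex\int x^{-3/2}|z|^2\leq C\,\Ex\int x^{5/2}|f|^2 .$$
It remains to let $\lambda\to0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{liouville}.}
\emph{Step 1: symmetry.} Let $w=u_k-u_l\in C(\R,H^1_0(\R_+))$, extended as an odd function. The real differential of $z\mapsto2|z|^2z$ is symmetric, with eigenvalues $2|z|^2$ and $6|z|^2$. Let $\VV$ be its average over the segment from $u_l$ to $u_k$, extended evenly. Then $iw_t+w_{xx}=\VV w$ on $\R^2$. Proposition \ref{as} gives
$$0\leq\VV\leq6\cdot\frac5{4x^2}=\frac{15}{2x^2},$$
and Lemma \ref{meanlem} gives condition $3)$. By Proposition \ref{morawetz}, $u_1=\dots=u_N=:u$ almost surely.

\emph{Step 2: the Darboux transform.} Now $u$ solves \eqref{NLS} on a single edge, with the condition $u_x(t,0)+\gamma u(t,0)=0$. Put
$$\beta=\gamma-\int_0^x\rho,\qquad w=u_x+\beta u .$$
For a regular solution of this problem we have $w\in C(\R,H^1_0(\R_+))$, $j(t,0)=0$ and $\beta_t=2j$. Since $\rho_x+2ij=2\bar uu_x$,
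$$iw_t+w_{xx}=2\rho w+(\rho_x+2ij)u-2\rho u_x=2\rho w .$$
So the odd extension of $w$ solves this equation on $\R^2$, with $\rho$ extended evenly. By density the same holds for every $H^1$-solution, with $w\in C(\R,L^2(\R))$.

Condition $1)$ holds for $\VV=2\rho$. For large $x$,
$$\partial_x(J*w)=J'*u_x+J*(\beta u_x-\rho u),$$
so condition $3)$ follows from Lemma \ref{meanlem} and Proposition \ref{as}. Hence $w=0$ almost surely, and Lemma \ref{sw}$(ii)$ finishes the proof. \hfill$\square$

\subsection{Proofs of the main results}
\

\noindent{\it Proof of Theorem \ref{main}.}
Let $\bb V\in\Omega$. By the Krylov--Bogolyubov theorem, the weak closure of its orbit carries an invariant probability measure. By Theorem \ref{liouville}, this closure contains some $\bb\Phi\in\mathcal S$.

The uniform bound \eqref{H1} makes $Q$ weakly continuous on $\Omega$, so $Q(\bb V)=Q(\bb\Phi)$. Theorem \ref{limitset}$(iii)$ gives $E(\bb V)=E(\bb\Phi)=E_\infty$. If $\alpha\geq0$, we conclude that $\Omega=\{0\}$. If $\alpha<0$, Lemma \ref{sw}$(i)$ shows that
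$$\Omega\subset\{e^{i\vartheta}\bb\Phi_{\omega_+}:\vartheta\in\R\},$$
where $\omega_+$ is the unique frequency with $E(\bb\Phi_{\omega_+})=E_\infty$. The inequalities $Q(\bb\Phi_{\omega_+})\leq Q(\bb U_0)$ and $E_\infty\leq E(\bb U_0)$ are exactly \eqref{freq}.

If $\omega_+=\gamma^2$, take $\vartheta(t)=\gamma^2t$. Otherwise let $c(t)$ be the $L^2(\mathcal G)$-product of $\bb U(t)$ and $\bb\Phi_{\omega_+}$. Along any sequence $t_n\to+\infty$ with $\bb U(t_n)\rightharpoonup e^{i\vartheta_0}\bb\Phi_{\omega_+}$, the weak form of \eqref{NLS} gives
$$c(t_n)\to e^{i\vartheta_0}Q(\bb\Phi_{\omega_+}),\qquad c'(t_n)\to i\omega_+e^{i\vartheta_0}Q(\bb\Phi_{\omega_+}).$$
So for large $t$ we may take $\vartheta=\arg c$, and then $\vartheta'\to\omega_+$.

In all cases the difference in \eqref{conv}, or $\bb U(t)$ itself if $\alpha\geq0$, tends to zero weakly in $\EE$. Theorem \ref{limitset}$(iii)$ upgrades this to convergence in $H^1_{\rm loc}(\mathcal G)$. Theorem \ref{limitset}$(i)$ then gives convergence in $L^\infty(\mathcal G)$. \hfill$\square$

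\medskip
\noindent{\it Proof of Theorem \ref{cor}.}
By Lemma \ref{sw}$(i)$, both bounds in \eqref{freq} tend to $\sqrt\omega$ as $\bb U_0\to\bb\Phi_\omega$. This gives $(i)$. If $E(\bb U_0)<0$, the upper bound is smaller than $\gamma$, which gives $(ii)$. In $(iii)$, some sequence $\bb U(t_n)$ converges in $\EE$ to an element of $\mathcal S$. This element has the same mass and energy as $\bb U_0$, so $\bb U_0\in\mathcal S$ by Lemma \ref{sw}$(i)$. \hfill$\square$

\section*{Appendix}
We verify the two algebraic lemmas. Both express the Zakharov--Shabat structure \cite{ZS1} of the equation $u_t=iu_{xx}-2i\rho u$.

\medskip
\noindent{\it Proof of Lemma \ref{law}.}
The fixed point equation shows that $m=h/\kappa$ belongs to $C^1(\R,L^2)$ and satisfies $m_x=X(m)$, where $X(m)=\kappa m-u+\bar um^2$. Put
$$Y(m)=i\big[(\kappa^2-2\rho)m-\kappa u-u_x+(\kappa\bar u-\bar u_x)m^2\big].$$
Comparing the coefficients of $1$, $m$ and $m^2$, we see that the equation for $u$ implies the polynomial identity $X_t+X_mY=Y_x+Y_mX$. So $\Delta=m_t-Y(m)\in L^2(\R_+)$ satisfies $\Delta_x=(\kappa+2\bar um)\Delta$. For large $\kappa_0$ the coefficient has positive real part, and hence $\Delta=0$. It follows that
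$$(\bar um)_t=i\partial_x\big[(\kappa\bar u-\bar u_x)m-\rho\big].$$
We have $\bar up=\kappa^2\bar um-\kappa\rho$ and $\rho_t=i\partial_x(\bar uu_x-\bar u_xu)$. Therefore $(\bar up)_t=i\partial_xF_1$, where, by \eqref{peq},
$$F_1=\kappa\bar u(p-u_x)-\bar u_xp=\bar up_x-Z_\kappa .$$
Also $(\bar uu_x)_t=i\partial_xF_2$ with $F_2=\bar uu_{xx}-|u_x|^2-\rho^2$. Again by \eqref{peq}, $Z_\kappa=(\partial_x-\kappa)(\bar up)+\kappa\bar uu_x$. So the flux of $Z_\kappa$ is $\partial_xF_1-\kappa F_1+\kappa F_2$. Using the first expression for $F_1$ in $\partial_xF_1$ and the second in $\kappa F_1$, we find that this flux equals
$$2\kappa\bar u_x(p-u_x)-\partial_x(\bar u_xp)+\kappa\bar u^2(h^2-u^2)=F .\eqno\square$$

\medskip
\noindent{\it Proof of Lemma \ref{lax}.}
Let $c(y)=\int_y^\infty\bar uv$, so that $c+\bar c=M^2-\rho$. Then
$$q:=v'-Mv+(c+\bar c)u=u''-2\rho u=-iu_t .$$
Since $Bu=Mv-\bar cu$ and $Lv=v'+cu$, we get $q+Bu=Lv$. This is the second identity.

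Integration by parts gives $[\partial,K(f,g)]=K(f',g)+K(f,g')$. Fubini's theorem gives
$$K(f,g)K(f_1,g_1)=K(bf,g_1)-K(f,\bar bg_1),\qquad b(y)=\int_y^\infty\bar gf_1 .$$
Using $u'=v-Mu$, we obtain
\begin{align*}
[\partial,B]&=K(v',u)-K(u,v')-K(v,Mu)+K(Mu,v),\\
[K(u,u),B]&=K(q-v',u)-K(u,q-v')+K(v,Mu)-K(Mu,v).
\end{align*}
The sum is $K(q,u)-K(u,q)=-iK(u_t,u)-iK(u,u_t)=-i\partial_tL$. \hfill$\square$

\end{document}
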